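\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}
\usepackage[a4paper,width=160mm,top=27mm,bottom=27mm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\pt}{\partial}
\newcommand{\vare}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diver}{\operatorname{div}}

\begin{document}

\title{Finite time blow-up below ground states for focusing NLS on $\R^d\times\T$ and $\R^d$ via adaptive virial multipliers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
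We consider the equation
\begin{align}
i\pt_t u+\Delta u=-|u|^\alpha u\tag{NLS}
\end{align}
on the waveguide $\R^d\times\T$, for all $d\geq1$ and $\alpha\in(\frac4d,\frac4{d-1})$. We prove that every $H^1$-solution with energy below the ground state level and negative semivirial blows up in finite time in both directions. No decay or symmetry is assumed, and the lifespan is bounded in terms of the mass and the energy gap. This removes the finite variance hypothesis from a theorem of Luo and completes the scattering/blow-up dichotomy in the energy space. The same proof works on $\R^d$ whenever the critical Sobolev index satisfies $s_c\in(0,1)\setminus\{\frac12\}$. Together with the recent results of Yang and Liu--Yang for $s_c\leq\frac12$, it establishes the Holmer--Roudenko blow-up conjecture in the whole intercritical range. The main tool is a bounded virial multiplier, built from the logarithm of the mass density by a matrix-valued flow across scales.
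\end{abstract}

\section{Introduction and main results}
This paper concerns the focusing nonlinear Schr\"odinger equation
\begin{align}\label{nls}
i\pt_t u+\Delta u=-|u|^\alpha u
\end{align}
on $\R^d_x\times\T_y$, where $\T=\R/2\pi\mathbb Z$, $d\geq1$ and $\frac4d<\alpha<\frac4{d-1}$. Its mass, energy and \textit{semivirial} are
\begin{gather*}
M(u)=\|u\|_2^2,\qquad E(u)=\frac12\|\nabla u\|_2^2-\frac1{\alpha+2}\|u\|_{\alpha+2}^{\alpha+2},\qquad
Q(u)=\|\nabla_xu\|_2^2-\frac{\alpha d}{2(\alpha+2)}\|u\|_{\alpha+2}^{\alpha+2},
\end{gather*}
where $\nabla=\nabla_{x,y}$. The ground state level at mass $c>0$ is
\begin{align}\label{mc}
m_c:=\inf\{E(u):u\in H^1,\ M(u)=c,\ Q(u)=0\}.
\end{align}

The Cauchy theory of \eqref{nls} in $H^1(\R^d\times\T)$ is due to Tzvetkov and Visciglia \cite{TV}, who also proved scattering for the defocusing equation. Ground states on product spaces were studied in the mass-subcritical case by Terracini, Tzvetkov and Visciglia \cite{TTV}. In the present range, Luo \cite{Luo1} introduced the problem \eqref{mc} and showed that $m_c$ is positive and attained by a standing wave. For solutions with $E(u)<m_{M(u)}$ the following is known.
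\begin{itemize}
\item If $Q(u(0))>0$, then $u$ is global and scatters in $H^1$ in both time directions. See \cite[Thm.~1.3]{Luo1} for $d\leq4$ and \cite{Luo2} for $d\geq5$.
\item If $Q(u(0))<0$ \textit{and} $|x|u(0)\in L^2$, then $u$ blows up in finite time \cite[Thm.~1.4]{Luo1}.
\end{itemize}

The weight in the second statement comes from Glassey's argument \cite{Glassey}, and removing it is an old problem already on $\R^d$. Ogawa and Tsutsumi \cite{OT} did so for radial data. For general data, Holmer and Roudenko \cite{HR} proved for the 3D cubic equation that the solution either blows up or becomes unbounded in infinite time, and they conjectured that the first alternative always holds. Their theorem was extended to other powers in \cite{AN,DWZ}. Very recently Yang \cite{Yang} proved the conjecture for the 3D cubic equation. Liu and Yang \cite{LY} then covered $d\geq2$ and $0<s_c\leq\frac12$, where $s_c=\frac d2-\frac2\alpha$.

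The method of \cite{Yang,LY} uses one-dimensional marginals of the mass and a Gagliardo--Nirenberg inequality on hyperplanes, which fails for $s_c>\frac12$ \cite[Rem.~3.3]{LY}. At small scales the waveguide problem has the index $\frac{d+1}2-\frac2\alpha\in(\frac12,1)$, so it lies entirely on the wrong side of this barrier. Waveguides are listed as an open direction in \cite[Sec.~1.4]{LY}. Two questions thus remain:
\begin{itemize}
\item[(i)] Does the sign of the semivirial decide between scattering and finite time blow-up for \textit{all} data in $H^1(\R^d\times\T)$ below the ground state level?
\item[(ii)] Does the Holmer--Roudenko conjecture hold on $\R^d$ for $\frac12<s_c<1$?
\end{itemize}
We show that the answer to both is yes. Throughout, $I_{\max}$ denotes the maximal lifespan of a solution.

\begin{theorem}[Finite time blow-up on the waveguide]\label{thm wave}
Let $d\geq1$, $\alpha\in(\frac4d,\frac4{d-1})$ and $c,\nu>0$. There exists $T=T(d,\alpha,c,\nu)<\infty$ such that every $H^1$-solution of \eqref{nls} on $\R^d\times\T$ with
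$$M(u)=c,\qquad E(u)\leq m_c-\nu,\qquad Q(u(0))<0$$
satisfies $|I_{\max}|\leq T$. In particular, $u$ blows up in finite time in both directions.
\end{theorem}

By \eqref{mc}, the semivirial of a nonzero function below the ground state level cannot vanish. The scattering results quoted above therefore give the following.

\begin{corollary}[Dichotomy in the energy space]
Let $u\neq0$ be an $H^1$-solution on $\R^d\times\T$ with $E(u)<m_{M(u)}$. Either $Q(u(0))>0$ and $u$ scatters in both time directions, or $Q(u(0))<0$ and $u$ blows up in finite time in both directions.
\end{corollary}

On $\R^d$ we define $M,E,Q$ by the same formulas and write $\widehat m_c$ for the infimum \eqref{mc}. It is the energy of the Euclidean ground state rescaled to mass $c$.

\begin{theorem}[Finite time blow-up on Euclidean space]\label{thm eucl}
Let $d\geq1$, $s_c\in(0,1)\setminus\{\frac12\}$ and $\nu\in(0,1]$. Every $H^1$-solution of \eqref{nls} on $\R^d$ with $E(u)\leq(1-\nu)\widehat m_{M(u)}$ and $Q(u(0))<0$ satisfies
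$$|I_{\max}|\leq C(d,\alpha,\nu)\,M(u)^{1/s_c}.$$
\end{theorem}

The case $s_c=\frac12$, which forces $d\geq2$, is contained in \cite[Thm.~1.1]{LY}. Hence the conjecture holds for all $0<s_c<1$. In particular, every nonzero $H^1$-solution of non-positive energy blows up in finite time.

Both theorems follow from estimates that need no threshold assumption.

\begin{theorem}[A priori bounds]\label{thm apriori}
Let the domain and $\alpha$ be as in Theorem \ref{thm wave} or Theorem \ref{thm eucl}. Let $M_0,E_0>0$ and let $u$ be an $H^1$-solution with $M(u)\leq M_0$ and $E(u)\leq E_0$.
\begin{itemize}
\item[(i)] If $t_1<t_2$, $h>0$ and $[t_1-h,t_2+h]\subset I_{\max}$, then
$$\int_{t_1}^{t_2}\|\nabla u(t)\|_2^2\,dt\leq C(d,\alpha,M_0,E_0)\,(t_2-t_1+h+h^{-1}).$$
\item[(ii)] If $Q(u(t))\leq-\nu<0$ on an interval $I\subset I_{\max}$, then $|I|\leq C(d,\alpha,M_0,E_0,\nu)$.
\item[(iii)] If $[0,\infty)\subset I_{\max}$ and $Q(u(t))\leq0$ for all $t\geq0$, then $\frac1T\int_0^T|Q(u(t))|\,dt\to0$ as $T\to\infty$.
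\end{itemize}
\end{theorem}

\begin{remark}
Theorem \ref{thm wave} fails for $\nu=0$. For large $c$ one has $m_c=2\pi\widehat m_{c/2\pi}$ \cite[Thm.~1.2]{Luo1}. The Euclidean threshold solution of \cite{DR,CFR} that converges to the ground state from above, rescaled and viewed as a $y$-independent function, then has energy $m_c$, has negative semivirial and is global forward in time. Our method requires $4/\alpha\notin\mathbb Z$, and we make no claim about the mass-critical and energy-critical endpoints.
\end{remark}

From \cite{Yang,LY} we take the overall plan: use a bounded multiplier that depends on the solution and whose time derivative contributes with a good sign, make errors small by averaging over a long logarithmic range, and conclude with a Riccati inequality. Our multiplier is different and is constructed in the full dimension $n$ of the domain. Put $k=\lceil4/\alpha\rceil$. The steps are as follows.
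\begin{itemize}
\item[(i)] Let $\rho_r$ be the mass density mollified at scale $r$. Near points that carry a substantial part of a large potential energy, $\rho_r$ grows roughly like $r^{-4/\alpha}$ or faster as $r$ decreases.
\item[(ii)] Since $4/\alpha>k-1$, this growth forces the smoothed Hessian of $-r^2\log\rho_r$ to have positive trace on every subspace of dimension $n-k+1$, on average over scales. The computation is in the spirit of the classical relation between entropy and Fisher information \cite{Stam}.
\item[(iii)] We superpose the fields $-r^2\nabla\log\rho_r$, choosing the shape of the mollifier at each point and scale by a matrix ODE. Up to small errors, the resulting field $a$ has $Da\leq1$ everywhere, and $Da$ has $k$ eigenvalues equal to $1$ at the points in (i).
\item[(iv)] Since $k\alpha>4$, a virial in $k$ directions is still mass-supercritical, which handles the times of large potential energy. At the remaining times only large scales are active. These do not see the torus and reproduce the semivirial.
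\end{itemize}
The passage from the real number $4/\alpha$ to the integer $k$ was suggested by the structure theory of divergence-free matrix measures \cite{DPR}, although no result of that theory is used.

\subsubsection*{Outline of the paper}
Section \ref{sec density} contains the estimates for mollified densities. In Section \ref{sec virial} we construct the multiplier and prove a virial inequality. The three theorems are deduced from it in Section \ref{sec blowup}.

\subsection{Notation and definitions}
We treat both settings at once. Let $\Omega$ be $\R^d\times\T$ or $\R^d$, let $n\in\{d+1,d\}$ be its dimension, and let $z$ denote its points. In both cases
\begin{align}\label{range}
n-2<\frac4\alpha<d,\qquad k-1<\frac4\alpha<k\quad\text{for an integer }k\in[1,d].
\end{align}
Functions on $\R^d\times\T$ are identified with periodic functions on $\R^n$. Convolutions are taken on $\R^n$, while norms and unlabelled spatial integrals are taken on $\Omega$. Convolution with an even kernel is then a symmetric operator.

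For matrices, $|A|$ is the operator norm, $A:A'=\tr(AA')$, and scalars stand for multiples of the identity. We write $\la z\ra=(1+|z|^2)^{1/2}$. Scales are parametrized by $\sigma\in\R$, and we always put
$$r=e^{-\sigma},\qquad \xi=(z'-z)/r.$$

For a solution $u$ we set
$$K(t)=\|\nabla u(t)\|_2^2,\qquad P(t)=\|u(t)\|_{\alpha+2}^{\alpha+2},\qquad j=2\operatorname{Im}(\bar u\nabla u),\qquad p_l=\frac{l\alpha}{2(\alpha+2)}.$$
Solutions are the maximal solutions $u\in C(I_{\max};H^1)$ given by the local theory \cite{Caz,TV,Luo1}. They conserve $M$ and $E$, and $K(t)\to\infty$ at a finite endpoint of $I_{\max}$. They satisfy $\pt_t|u|^2+\diver j=0$ and the usual virial identity
\begin{align}\label{virial}
\frac d{dt}\int a\cdot j=\int\pt_ta\cdot j+4\operatorname{Re}\int\nabla\bar u\cdot Da\,\nabla u-4p_1\int\diver a\,|u|^{\alpha+2}+\int\nabla\diver a\cdot\nabla|u|^2
\end{align}
for $\R^n$-valued fields $a\in C^1_tL^\infty(\Omega)\cap C_tW^{2,\infty}(\Omega)$. At $H^1$-regularity, \eqref{virial} is obtained by mollifying the equation. The nonlinear term passes to the limit because, locally in time, $u$ and $\nabla u$ lie in a Strichartz space whose dual contains $|u|^\alpha u$.

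\section{Mollified mass densities}\label{sec density}

\subsection{Some elementary inequalities}
Fix $N\geq n+3$ and consider the probability density
$$\Gamma(z)=c_N\Big(1+\frac{|z|^2}{2N}\Big)^{-N}$$
on $\R^n$. For a positive definite symmetric matrix $B$ let $\Gamma^B_\sigma(z)=r^{-n}\det B\;\Gamma(Bz/r)$. Given $u\in H^1(\Omega)$ and a constant $\rho_*\in(0,1]$, define
\begin{gather*}
\rho=\rho_*+|u|^2,\qquad\rho^B_\sigma=\Gamma^B_\sigma*\rho,\qquad\ell^B_\sigma=\log\rho^B_\sigma,\qquad h^B_\sigma=\Gamma^B_\sigma*\ell^B_\sigma,\qquad H^B_\sigma=-r^2D^2h^B_\sigma.
\end{gather*}
We omit $B$ when it is the identity. In this section implicit constants may depend on $n,\alpha,N,B$, but not on $u$, $\rho_*$ or $\sigma$.

The polynomial decay of $\Gamma$ gives
\begin{equation}\label{kernel}
\begin{gathered}
\Gamma^B_\sigma\sim\Gamma_\sigma,\qquad r^i|\nabla^i\Gamma^B_\sigma(z)|\lesssim\la z/r\ra^{-i}\Gamma_\sigma(z),\qquad\Gamma(z+z')\leq(1+|z'|)^{2N}\Gamma(z),\\
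\Gamma_\sigma*\Gamma_{\sigma'}\lesssim\Gamma_{\sigma'}\quad\text{for }\sigma'\leq\sigma.
\end{gathered}
\end{equation}
Consequently, for $i=1,2,3$,
\begin{equation}\label{logs}
\begin{gathered}
|\pt_\sigma\ell_\sigma|+r^i|\nabla^i\ell^B_\sigma|+r^i|\nabla^ih^B_\sigma|+|\ell^B_\sigma-\ell_\sigma|+|h^B_\sigma-\ell_\sigma|\lesssim1,\\
|\ell_\sigma(z')-\ell_\sigma(z)|\leq2N\log(1+|\xi|).
\end{gathered}
\end{equation}
For $r\geq1$ the periodization of $\Gamma_\sigma$ in $y$ is comparable to $r^{-d}\la x/r\ra^{1-2N}$. Hence, in both settings,
\begin{align}\label{coarse}
r^{-d}\rho_0\lesssim\rho_\sigma\leq\rho_*+Cr^{-d}M(u)\qquad(r\geq1),
\end{align}
where $\rho_0$ means $\rho_\sigma$ at $\sigma=0$. The monotonicity of $\Gamma$ and H\"older's inequality give
\begin{align}\label{fine}
\rho_\sigma\lesssim r^{-n}\rho_0,\qquad\rho_\sigma\leq1+Cr^{-\frac{2n}{\alpha+2}}\|u\|^2_{\alpha+2}\qquad(r\leq1).
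\end{align}
Finally, on the waveguide $\pt_y\nabla h^B_\sigma$ has mean zero in $y$, so it is bounded by $C\|\nabla^3h^B_\sigma\|_\infty$. With $e_y$ the unit vector in the $y$-direction, this yields
\begin{align}\label{ydir}
|H^B_\sigma e_y|\lesssim r^{-1}.
\end{align}

\subsection{An entropy inequality}
The next lemma converts growth of the density into positivity of $H^B_\sigma$. Its constants do not depend on $B$.

\begin{lemma}[Entropy inequality]\label{lem entropy}
Let $\theta=\frac{n+2}{2N}$ and $\widetilde H=B^{-1}H^B_\sigma B^{-1}$. Then $|\widetilde H|\leq N$. Moreover, for $l\in\{1,\dots,n\}$ and every orthogonal projection $\Pi$ of rank $n-l+1$,
\begin{align}\label{entropy}
2\,\Pi:\widetilde H\geq(1+\theta)\pt_\sigma h^B_\sigma-(l-1)-C_nN^{-1/2},
\end{align}
where $C_n$ depends only on $n$.
\end{lemma}

\begin{proof}
Periodicity plays no role here, so the substitution $z\mapsto Bz/r$ reduces the claim to $B=1$ and $\sigma=0$. We drop the indices of $\ell,h,H$. In this proof the $O$-constants depend only on $n$. Put $U=-\log\Gamma$ and $q=|z|^2/2N$. Then
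$$\nabla U=\frac z{1+q},\qquad|\nabla U|\leq\sqrt N,\qquad\int_{\R^n}\Gamma(\pt_iU)^2=\int_{\R^n}\Gamma\,\pt_i^2U\leq1.$$
It follows that $|\nabla\ell|\leq\sqrt N$. In any orthonormal basis we have $H_{ii}=(\Gamma\pt_iU)*\pt_i\ell$. Therefore $|H|\leq\sqrt N$, and
\begin{align}\label{cs}
2H_{ii}-\Gamma*(\pt_i\ell)^2\leq1.
\end{align}

Since $\pt_\sigma\Gamma_\sigma=\diver(z\Gamma)$ at $\sigma=0$,
$$\pt_\sigma h=\sum_i(z_i\Gamma)*\pt_i\ell+\Gamma*\pt_\sigma\ell.$$
We have $|z-\nabla U|\leq|z|^3/2N$, and the third moments of $\Gamma$ are bounded uniformly in $N\geq n+3$. So the first term equals $\tr H+O(N^{-1/2})$. As $\theta|\tr H|=O(N^{-1/2})$, this remains true after multiplying that term by $1+\theta$.

For the second term we compute
$$\frac{\diver(z\Gamma)}\Gamma=n-\frac{|z|^2}{1+q},\qquad-\frac{\Delta\Gamma}\Gamma=\frac n{1+q}-\Big(1+\frac1N\Big)\frac{|z|^2}{(1+q)^2}\geq n-(1+\theta)\frac{|z|^2}{1+q}.$$
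Thus $(1+\theta)\diver(z\Gamma)\leq\theta n\Gamma-\Delta\Gamma$. Convolving with $\rho$ and dividing by $\Gamma*\rho$ gives
$$(1+\theta)\pt_\sigma\ell\leq\theta n-\Delta\ell-|\nabla\ell|^2.$$
Altogether,
$$(1+\theta)\pt_\sigma h\leq\sum_{i=1}^n\big(2H_{ii}-\Gamma*(\pt_i\ell)^2\big)+O(N^{-1/2}).$$
Choose a basis adapted to $\Pi$. We use \eqref{cs} for the $l-1$ vectors in the kernel of $\Pi$, and discard the negative term for the others. This proves \eqref{entropy}.
\end{proof}

\subsection{Maximal and square function estimates}
Let $F=\rho^{1/2}$, so that $|\nabla F|\leq|\nabla u|$. Put $p=\max\{1,\frac{2n}{n+2}\}<2$ and $G=(\mathcal M|\nabla u|^p)^{1/p}$, where $\mathcal M$ is the Hardy--Littlewood maximal operator on $\R^n$. Dominating $\mathcal M$ by iterated one-dimensional maximal operators, we see that $\|G\|_2\lesssim\|\nabla u\|_2$ also in the periodic case.

\begin{lemma}\label{lem square}
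For almost every $z$ and all $z',\sigma$,
\begin{align}\label{pointwise}
|F(z)-\rho_\sigma(z)^{1/2}|\lesssim rG(z),\qquad F(z)|\nabla\ell^B_\sigma(z')|\lesssim\la\xi\ra^{\frac{n+3}2}G(z).
\end{align}
Moreover,
\begin{align}\label{square}
\int_\R\|F\,r^2\nabla^3h^B_\sigma\|_2^2\,d\sigma\lesssim\|\nabla u\|_2^2.
\end{align}
\end{lemma}

\begin{proof}
Let $z$ be a Lebesgue point of $F$. The Sobolev--Poincar\'e inequality and telescoping over dyadic balls show that the mean of $|F-F(z)|^2$ over the ball of radius $R$ about $z$ is $\lesssim R^2G(z)^2$ for every $R>0$. Since
$$\Gamma^B_\sigma(z'-z'')\lesssim\la\xi\ra^{n+3}r^{-n}\la(z-z'')/r\ra^{-n-3},$$
a dyadic summation gives
$$D(z')^2:=\big(\Gamma^B_\sigma*|F-F(z)|^2\big)(z')\lesssim\la\xi\ra^{n+3}r^2G(z)^2.$$
Put $\Phi=(\rho^B_\sigma)^{1/2}$. The triangle inequality yields $|\Phi(z')-F(z)|\leq D(z')$, which contains the first bound in \eqref{pointwise}.

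For the second bound it suffices to show $F(z)|\nabla\ell^B_\sigma(z')|\lesssim D(z')/r$. If $D(z')\geq F(z)/2$, this follows from \eqref{logs}. Otherwise $\Phi(z')\sim F(z)$, and we use
$$|\nabla\rho^B_\sigma(z')|=\big|\nabla\Gamma^B_\sigma*(F^2-F(z)^2)\big|(z')\lesssim r^{-1}D(z')\big(\Phi(z')+F(z)\big).$$

To prove \eqref{square}, we claim that at the point $z$
\begin{align}\label{third}
F\,r^2|\nabla^3h^B_\sigma|\lesssim r^2\big|\nabla^3(\Gamma^B_\sigma*\Gamma^B_\sigma*F)\big|+\min\Big\{\frac Fr,\frac{rG^2}F\Big\}.
\end{align}
Let $c>0$ be a small constant. If $rG(z)>cF(z)$, then \eqref{third} follows from \eqref{logs}. If $rG(z)\leq cF(z)$, then $\Phi(z)\geq F(z)/2$. Hence $s:=\Phi(z')/F(z)$ satisfies $s\gtrsim\la\xi\ra^{-N}$ and $|s-1|\leq D(z')/F(z)$. We also have
$$s^2-1=\frac{2(\Gamma^B_\sigma*F)(z')}{F(z)}-2+\frac{D(z')^2}{F(z)^2},\qquad|\log s^2-(s^2-1)|\lesssim(s-1)^2\big(1+\log_+(1/s)\big).$$
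Therefore
$$\ell^B_\sigma(z')=2\log F(z)-2+\frac{2(\Gamma^B_\sigma*F)(z')}{F(z)}+O\Big(\la\xi\ra^{n+4}\frac{r^2G(z)^2}{F(z)^2}\Big).$$
Integrating against $\nabla^3\Gamma^B_\sigma(z-z')$ proves \eqref{third}.

The square of the minimum in \eqref{third} has $\sigma$-integral $\lesssim G^2$. The other term is a Fourier multiplier applied to $\nabla F$, with symbol bounded at frequency $\zeta$ by $C\min\{|r\zeta|^2,|r\zeta|^{-1}\}$. Plancherel's theorem completes the proof.
\end{proof}

The following consequence uses Hedberg's optimization argument \cite{Hedberg}.

\begin{corollary}\label{cor hedberg}
Let $A,\gamma>0$. At almost every point $z$ where $\rho_\sigma(z)\leq Ar^{-\gamma}$ for all $r\leq1$, we have
$$|u|^{2+4/\gamma}\lesssim_\gamma A^{2/\gamma}(G^2+|u|^2).$$
\end{corollary}

\begin{proof}
This is clear if $|u|\leq2A^{1/2}$. Otherwise choose $r<1$ with $A^{1/2}r^{-\gamma/2}=|u|/2$. Then \eqref{pointwise} gives $|u|\lesssim rG$, and the claim follows.
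\end{proof}

\section{An adaptive virial inequality}\label{sec virial}
The goal of this section is the following estimate.

\begin{proposition}[Adaptive virial inequality]\label{prop main}
Assume \eqref{range}, and let $M_0,\Lambda>0$ and $\beta\in(0,1)$. For a solution $u$ with $M(u)\leq M_0$ put
$$\mathcal D(t)=\begin{cases}-Q(u(t)),&P(t)\leq\Lambda,\\ p_kP(t)-K(t),&P(t)>\Lambda.\end{cases}$$
There is $C=C(n,d,\alpha,M_0,\Lambda,\beta)$ such that for all $t_1<t_2$ in $I_{\max}$,
\begin{align}\label{main}
\int_{t_1}^{t_2}\mathcal D\,dt\leq n\beta\int_{t_1}^{t_2}(M_0+K+P)\,dt+C\big(K(t_1)^{1/2}+K(t_2)^{1/2}\big).
\end{align}
\end{proposition}

\subsection{Construction of the multiplier}
\subsubsection*{Fixed constants}
By \eqref{range} we can choose $\gamma$ with
$$\max\Big\{k-1,\frac{2n}{\alpha+2}\Big\}<\gamma<\frac4\alpha.$$
Let $\delta=\frac14\min\{\gamma-k+1,\frac12\}$. Fix $N\geq n+3$ with $C_nN^{-1/2}\leq2\delta$, and fix $\kappa$ with
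\begin{align}\label{kappa}
2^n\beta^{-n}e^{1-\kappa\delta/4}\leq\beta^n.
\end{align}
For a symmetric matrix $S$ with $-\beta<S<1$ define
$$X(S)=(1-S)(S+\beta)^{-1},\qquad B(S)=\big((1-S)(S+\beta)\big)^{1/2}.$$
Let $\mathcal K$ be the compact set of those $S$ for which $e^{-L}\leq\beta X(S)\leq e^L$, where $L=2\kappa(N+1)+1$. By compactness there are finitely many positive definite matrices $B_i$ and smooth, compactly supported functions $\pi_i\geq0$ on the symmetric matrices such that $\sum_i\pi_i=1$ on $\mathcal K$ and
\begin{align}\label{partition}
\big|B(S)^{-1}B_i\widetilde HB_iB(S)^{-1}-\widetilde H\big|\leq\frac\delta{2n}\qquad\text{if }S\in\mathcal K\cap\operatorname{supp}\pi_i\text{ and }|\widetilde H|\leq N.
\end{align}
We abbreviate the superscript $B_i$ to $i$.

For the rest of this section, implicit constants depend only on the objects chosen so far, hence only on $n,d,\alpha,\beta$. They do \textit{not} depend on $M_0$, $\Lambda$, $u$ or the parameters introduced next.

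\subsubsection*{The weight}
Let $\vare>0$ be small in terms of the fixed constants. Let $\eta,R>1$ be parameters, to be chosen in Section \ref{sec proof prop}. Define the continuous threshold
$$\lambda(\sigma)=\eta\cdot\begin{cases}r^{-\gamma},&r\leq1,\\ r^{-d-1},&1\leq r\leq R,\\ R^{-3/2}r^{-d+1/2},&r\geq R.\end{cases}$$
Its logarithmic derivative is bounded by $d+1$ and satisfies
\begin{align}\label{slope}
\pt_\sigma\log\lambda\geq k-1+4\delta\quad\text{for a.e. }\sigma,\qquad\pt_\sigma\log\lambda\geq d-1+4\delta\quad\text{for a.e. }\sigma<0.
\end{align}
For $R'>R$ put $\sigma_-=-\log R'$ and $\rho_*=(R')^{-d}$. We apply Section \ref{sec density} to $u(t)$ and set
$$g_\sigma=\ell_\sigma-\log\lambda(\sigma).$$
By \eqref{coarse}, $e^{g_{\sigma_-}}\lesssim(1+M_0)R^{3/2}(R')^{-1/2}$. We fix $R'=R'(\vare,R,M_0)$ so large that
\begin{align}\label{initial}
e^{\vare g_{\sigma_-}}\leq\vare\quad\text{for all }t,z.
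\end{align}
For $\sigma\geq\sigma_-$ define
$$J_\sigma=1+\vare\int_{\sigma_-}^\sigma e^{\vare g_{\sigma'}}\,d\sigma',\qquad w_\sigma=\frac{\pt_\sigma J_\sigma}{J_\sigma^2}.$$
Thus $\int_{\sigma_-}^\tau w_\sigma\,d\sigma=1-J_\tau^{-1}\leq1$. The weight $w$ selects the first scales at which the density approaches the threshold.

\subsubsection*{The matrix flow and the multiplier}
For each $(t,z)$ let $S_\sigma(t,z)$ solve
\begin{align}\label{ode}
\pt_\sigma S_\sigma=\sum_iW^i_\sigma H^i_\sigma,\qquad W^i_\sigma:=\kappa\,w_\sigma\,\pi_i(S_\sigma),\qquad S_{\sigma_-}=0.
\end{align}
The right side is bounded and Lipschitz in $S$, so the solution is global. Given an arbitrary $\sigma_+>0$, we define
\begin{align}\label{multiplier}
a=-\sum_i\int_{\sigma_-}^{\sigma_+}r^2\,\Gamma^i_\sigma*\big(W^i_\sigma\nabla\ell^i_\sigma\big)\,d\sigma.
\end{align}
We have $\rho^i_\sigma\geq\rho_*$ and $\pt_t\rho^i_\sigma=-\diver\Gamma^i_\sigma*j$ with $j\in C_tL^1$. Hence $\ell^i_\sigma$ is $C^1$ in time with values in every space $C^m_b(\Omega)$. By smooth dependence in \eqref{ode}, the field $a$ is admissible in \eqref{virial}. By \eqref{logs} and \eqref{clock1} below,
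\begin{align}\label{bounded}
\|a\|_\infty\lesssim R'\quad\text{uniformly in }\sigma_+.
\end{align}

\subsection{Properties of the weight and of the matrix flow}
\begin{lemma}\label{lem clock}
There is a constant $C_1\geq1$, depending only on the fixed constants, such that
\begin{gather}
e^{\vare g_\sigma}\leq C_1J_\sigma,\qquad w_\sigma\leq C_1\vare,\label{clock1}\\
|\pt_\sigma w_\sigma|+r|\nabla w_\sigma|\lesssim\vare w_\sigma,\qquad w_\sigma(z')\leq(1+|\xi|)w_\sigma(z),\label{clock2}\\
\int_{\sigma_-}^\tau w_\sigma\,\pt_\sigma g_\sigma\,d\sigma\geq-\vare\qquad\text{for all }\tau\geq\sigma_-.\label{clock3}
\end{gather}
\end{lemma}

\begin{proof}
Since $|\pt_\sigma g|\lesssim1$, the function $e^{\vare g}$ changes by a bounded factor on $\sigma$-intervals of length $1/\vare$. If $\sigma-\sigma_-\geq1/\vare$, this gives $J_\sigma\gtrsim e^{\vare g_\sigma}$. Otherwise $e^{\vare g_\sigma}\lesssim1\leq J_\sigma$ by \eqref{initial}. This proves \eqref{clock1}.

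Next, $\log w_\sigma=\log\vare+\vare g_\sigma-2\log J_\sigma$, and $J_\sigma$ involves only scales $\geq r$. So the first bound in \eqref{clock2} follows from \eqref{logs} and \eqref{clock1}. In the same way $w_\sigma(z')\leq(1+|\xi|)^{6N\vare}w_\sigma(z)$, and we take $\vare\leq1/6N$.

Finally, $w\,\pt_\sigma g=J^{-2}\pt_\sigma e^{\vare g}$ and $J^{-2}$ is decreasing. An integration by parts and \eqref{initial} give \eqref{clock3}.
\end{proof}

The next lemma is where the integer $k$ appears.

\begin{lemma}[Saturation of eigenvalues]\label{lem flow}
We have $S_\sigma\in\mathcal K$ for all $\sigma\geq\sigma_-$, and in particular $-\beta<S_\sigma<1$. If $J_\tau\geq2$ at some point $(t,z)$, then at that point
$$\tr S_\tau\geq k-n\beta.$$
If in addition $\tau\leq0$, then $\tr S_\tau\geq d-n\beta$.
\end{lemma}

\begin{proof}
Write $X=X(S_\sigma)=(1+\beta)(S_\sigma+\beta)^{-1}-1$ and $\widetilde H^i=B_i^{-1}H^i_\sigma B_i^{-1}$. Note that $(S+\beta)^{-1}B(S)=X(S)^{1/2}$. As long as $S_\sigma\in\mathcal K$, Lemma \ref{lem entropy}, \eqref{partition} and \eqref{ode} give
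\begin{align}\label{xflow}
\pt_\sigma X=-(1+\beta)\kappa w\,X^{1/2}\bar HX^{1/2},\qquad\Big|\bar H-\sum_i\pi_i(S_\sigma)\widetilde H^i\Big|\leq\frac\delta{2n},
\end{align}
for a symmetric matrix $\bar H$ with $|\bar H|\leq N+1$. Thus $|\pt_\sigma\log(e\cdot Xe)|\leq2\kappa(N+1)w$ for every vector $e\neq0$. Since $X=\beta^{-1}$ initially and $\int w\,d\sigma\leq1$, the solution never reaches the boundary of $\mathcal K$.

Let $l=k$, or let $l=d$ if $\tau\leq0$, and put $m=n-l+1$. Denote by $x_1\geq\dots\geq x_n>0$ the eigenvalues of $X$ and by
$$e_m(X)=\sum_{|I|=m}x_I,\qquad x_I=\prod_{i\in I}x_i,$$
the sum of its principal minors of order $m$. We differentiate $e_m$ in an eigenbasis of $X$ and write $\Pi_I$ for the corresponding coordinate projections. Then \eqref{xflow} yields
$$\pt_\sigma\log e_m(X)=-(1+\beta)\kappa w\sum_{|I|=m}\frac{x_I}{e_m(X)}\,\Pi_I:\bar H.$$
The sum is a convex combination. Put $g^i=h^i_\sigma-\log\lambda$. By \eqref{entropy}, \eqref{slope} and the choice of $N$, we have $\Pi_I:\widetilde H^i\geq\frac{1+\theta}2\pt_\sigma g^i+\delta$ for $\sigma\leq\tau$. Hence
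\begin{align}\label{lyapunov}
\pt_\sigma\log e_m(X)\leq-(1+\beta)\kappa w\Big(\frac\delta2+\frac{1+\theta}2\sum_i\pi_i(S_\sigma)\pt_\sigma g^i\Big).
\end{align}

By \eqref{logs}, $|g^i-g|\lesssim1$. By Lemma \ref{lem clock} and $|\pt_\sigma S|\lesssim w$, we have $w\pi_i(S_\sigma)\lesssim\vare$ and $|\pt_\sigma(w\pi_i(S_\sigma))|\lesssim\vare w$. Integrating by parts and using \eqref{clock3}, we get
$$\sum_i\int_{\sigma_-}^\tau w\pi_i(S_\sigma)\pt_\sigma g^i\,d\sigma=\int_{\sigma_-}^\tau w\,\pt_\sigma g\,d\sigma+O(\vare)\geq-C\vare.$$
The assumption $J_\tau\geq2$ means $\int_{\sigma_-}^\tau w\,d\sigma\geq\frac12$. For small $\vare$, integrating \eqref{lyapunov} and using \eqref{kappa} gives at $\sigma=\tau$
$$x_m^m\leq e_m(X)\leq2^n\beta^{-n}e^{1-\kappa\delta/4}\leq\beta^m.$$
So the $l$ eigenvalues $x_m,\dots,x_n$ are at most $\beta$. An eigenvalue $x$ of $X$ corresponds to the eigenvalue $\frac{1-\beta x}{1+x}$ of $S$. Therefore $l$ eigenvalues of $S_\tau$ are at least $1-\beta$, and the others exceed $-\beta$. This gives $\tr S_\tau\geq l-n\beta$.
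\end{proof}

\subsection{Estimates for the multiplier}
\begin{lemma}[Spatial derivatives]\label{lem space}
We have $|Da-S_{\sigma_+}|\lesssim\vare$ and $\|F\,\nabla\diver a\|_2\lesssim\vare^{1/2}K^{1/2}$.
\end{lemma}

\begin{proof}
Differentiating \eqref{ode} in $z$ and using \eqref{logs} and Lemma \ref{lem clock}, we find
$$|\pt_\sigma\nabla S|\lesssim w|\nabla S|+\vare e^\sigma.$$
Gronwall's inequality and $\int w\,d\sigma\leq1$ give $|\nabla S_\sigma|\lesssim\vare/r$. With \eqref{clock2} it follows that
\begin{align}\label{Wspace}
r|\nabla W^i_\sigma|\lesssim\vare w_\sigma,\qquad|W^i_\sigma(z')-W^i_\sigma(z)|\lesssim\vare w_\sigma(z)\la\xi\ra^2.
\end{align}

To compute $Da(z)$, we put the derivative on the kernel in \eqref{multiplier} and replace $W^i_\sigma(z')$ by $W^i_\sigma(z)$. The main term is
$$\sum_i\int_{\sigma_-}^{\sigma_+}W^i_\sigma H^i_\sigma\,d\sigma=S_{\sigma_+}.$$
By \eqref{kernel}, \eqref{logs} and \eqref{Wspace}, the error is $O(\vare\int w\,d\sigma)=O(\vare)$.

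We do the same with two derivatives on the kernel, now estimating $\nabla\ell^i_\sigma$ in the error by \eqref{pointwise}. This gives
$$F|\nabla\diver a|\lesssim\sum_i\int_{\sigma_-}^{\sigma_+}w_\sigma\,F\,r^2|\nabla^3h^i_\sigma|\,d\sigma+\vare G.$$
Since $\int w^2\,d\sigma\lesssim\vare$, the claim follows from the Cauchy--Schwarz inequality and \eqref{square}.
\end{proof}

\begin{lemma}[Time derivative]\label{lem time}
We have $\int\pt_ta\cdot j\leq C\vare K$.
\end{lemma}

\begin{proof}
We split the proof into three steps.

\subsubsection*{Step 1: Time derivatives of the weights}
Let $\Gamma^\flat_\sigma(z)=\la z/r\ra^{-2}\Gamma_\sigma(z)$ and define
$$v_\sigma=\frac{\Gamma_\sigma*|j|}{\rho_\sigma},\qquad b_\sigma=\Gamma^\flat_\sigma*v_\sigma,\qquad V_\sigma=b_\sigma+\int_{\sigma_-}^\sigma e^{-(\sigma-\sigma')/2}b_{\sigma'}\,d\sigma'.$$
The functions $v_\sigma$, $b_\sigma$ and $w_\sigma$ change by at most a bounded factor on balls of radius $r$. In particular $v_\sigma\lesssim b_\sigma\leq V_\sigma$. By Fubini's theorem we also have
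\begin{align}\label{Vsum}
\int_{\sigma_-}^\sigma e^{\sigma'}V_{\sigma'}\,d\sigma'\lesssim e^\sigma V_\sigma.
\end{align}
The continuity equation and \eqref{kernel} give
$$|\pt_t\ell_\sigma|+|\pt_t\ell^i_\sigma|\lesssim e^\sigma v_\sigma,\qquad|\pt_tH^i_\sigma|\lesssim e^\sigma b_\sigma.$$
By \eqref{clock1} and \eqref{Vsum} we get $|\pt_tJ_\sigma|\lesssim\vare J_\sigma e^\sigma V_\sigma$, and therefore $|\pt_tw_\sigma|\lesssim\vare w_\sigma e^\sigma V_\sigma$. Differentiating \eqref{ode} in $t$ now yields
$$|\pt_\sigma\pt_tS|\lesssim w|\pt_tS|+\vare e^\sigma V_\sigma.$$
By Gronwall's inequality and \eqref{Vsum}, $|\pt_tS_\sigma|\lesssim\vare e^\sigma V_\sigma$. Thus
\begin{align}\label{Wtime}
r|\pt_tW^i_\sigma|\lesssim\vare w_\sigma V_\sigma.
\end{align}

\subsubsection*{Step 2: The main term has a sign}
Put $j^i_\sigma=\Gamma^i_\sigma*j$, so that $\pt_t\ell^i_\sigma=-\diver j^i_\sigma/\rho^i_\sigma$. We move the convolution in \eqref{multiplier} onto $j$ and integrate by parts:
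$$\int\pt_ta\cdot j=-\sum_i\int_{\sigma_-}^{\sigma_+}r^2\int\Big(W^i_\sigma\frac{(\diver j^i_\sigma)^2}{\rho^i_\sigma}+\nabla W^i_\sigma\cdot j^i_\sigma\,\frac{\diver j^i_\sigma}{\rho^i_\sigma}+\pt_tW^i_\sigma\;j^i_\sigma\cdot\nabla\ell^i_\sigma\Big)\,dz\,d\sigma.$$
The first term in the bracket is non-negative and can be dropped. For the others we use $|j^i_\sigma|+r|\diver j^i_\sigma|\lesssim\rho_\sigma v_\sigma$ together with \eqref{logs}, \eqref{Wspace} and \eqref{Wtime}. We obtain
\begin{align}\label{cross}
\int\pt_ta\cdot j\leq C\vare\int_{\sigma_-}^{\sigma_+}\int\rho_\sigma w_\sigma V_\sigma^2\,dz\,d\sigma.
\end{align}

\subsubsection*{Step 3: Summation over scales}
We first show that
\begin{align}\label{twoscale}
\int\rho_\sigma w_{\sigma'}b_{\sigma'}^2\lesssim\int w_{\sigma'}|\nabla u|^2\qquad\text{for }\sigma_-\leq\sigma'\leq\sigma.
\end{align}
The function $f=w_{\sigma'}b_{\sigma'}^2$ is essentially constant on balls of radius $e^{-\sigma'}$, so $f\lesssim\Gamma_{\sigma'}*f$. By the last bound in \eqref{kernel},
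$$\int\rho_\sigma f\lesssim\int(\Gamma_{\sigma'}*\rho_\sigma)f\lesssim\int\rho_{\sigma'}f.$$
It therefore suffices to treat $\sigma'=\sigma$. The Cauchy--Schwarz inequality and $|j|^2\leq4\rho|\nabla u|^2$ give
$$b_\sigma^2\lesssim\Gamma^\flat_\sigma*v_\sigma^2,\qquad\rho_\sigma v_\sigma^2\leq4\Gamma_\sigma*|\nabla u|^2.$$
From \eqref{clock2} and \eqref{kernel} we get
$$\Gamma^\flat_\sigma*(w_\sigma\rho_\sigma)\lesssim w_\sigma\,\Gamma_\sigma*\rho_\sigma\lesssim w_\sigma\rho_\sigma,\qquad\Gamma_\sigma*w_\sigma\lesssim w_\sigma.$$
Hence
$$\int\rho_\sigma w_\sigma b_\sigma^2\lesssim\int\rho_\sigma w_\sigma v_\sigma^2\lesssim\int w_\sigma\,\Gamma_\sigma*|\nabla u|^2\lesssim\int w_\sigma|\nabla u|^2,$$
which proves \eqref{twoscale}.

For small $\vare$, \eqref{clock2} implies $w_\sigma\leq e^{(\sigma-\sigma')/4}w_{\sigma'}$. Consequently
$$w_\sigma V_\sigma^2\lesssim w_\sigma b_\sigma^2+\int_{\sigma_-}^\sigma e^{-(\sigma-\sigma')/4}w_{\sigma'}b_{\sigma'}^2\,d\sigma'.$$
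We insert this into \eqref{cross}, apply \eqref{twoscale} and use $\int w\,d\sigma\leq1$. The lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{prop main}}\label{sec proof prop}
\begin{proof}[Proof of Proposition \ref{prop main}]
Write $S=S_{\sigma_+}$ and $\mathcal V(t)=\frac14\int a\cdot j$. Since $|\nabla|u|^2|\leq2F|\nabla u|$, the identity \eqref{virial} and Lemmas \ref{lem space} and \ref{lem time} give
\begin{align}\label{Vprime}
\mathcal V'\leq\operatorname{Re}\int\nabla\bar u\cdot S\nabla u-p_1\int\tr S\,|u|^{\alpha+2}+C\vare^{1/2}(K+P).
\end{align}
All constants $C$ in this proof depend only on the fixed constants. We may therefore regard $\vare$ as fixed and sufficiently small, and we now choose the remaining parameters.

\subsubsection*{Step 1: Choice of $\eta$}
Let $\gamma'=\gamma-\frac{2n}{\alpha+2}>0$. If $P(t)\leq\Lambda$, then \eqref{fine} shows that $e^{g_\sigma}\leq C_\Lambda\eta^{-1}e^{-\gamma'\sigma}$ for $\sigma\geq0$. Choose $\eta>1$ with $\eta\geq C_\Lambda$ and $(C_\Lambda/\eta)^\vare\leq\gamma'\vare$. Since $w\leq\vare e^{\vare g}$, we then have at every point
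\begin{align}\label{off}
\rho_\sigma\leq\eta r^{-\gamma}\quad(\sigma\geq0),\qquad\int_0^\infty w\,d\sigma\leq\vare,\qquad\text{whenever }P(t)\leq\Lambda.
\end{align}
At these times, on the waveguide, \eqref{ode}, \eqref{ydir} and \eqref{clock1} imply
$$|Se_y|\lesssim\int_{\sigma_-}^0\vare e^\sigma\,d\sigma+\int_0^\infty w\,d\sigma\lesssim\vare.$$
Since $S\leq1$, we conclude in both settings that
\begin{align}\label{kinetic}
\operatorname{Re}\int\nabla\bar u\cdot S\nabla u\leq\begin{cases}\|\nabla_xu\|_2^2+C\vare K,&P\leq\Lambda,\\ K,&P>\Lambda.\end{cases}
\end{align}

\subsubsection*{Step 2: The exceptional set}
Let $A=(2C_1)^{1/\vare}\eta$. For $\omega>0$ define
$$Z_{\sigma_+}(t)=\{z:\ \rho_0(z)<\omega\ \text{ and }\ \rho_\sigma(z)\leq Ar^{-\gamma}\text{ for all }\sigma\in[0,\sigma_+]\}.$$
These sets decrease to a set $Z(t)$ as $\sigma_+\to\infty$. On $Z(t)$ we also have $\rho_\sigma\lesssim\omega r^{-n}$ for $r\leq1$, by \eqref{fine}. Applying Corollary \ref{cor hedberg} twice, we get almost everywhere on $Z(t)$
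$$|u|^{2+4/\gamma}\lesssim A^{2/\gamma}(G^2+|u|^2),\qquad|u|^{2+4/n}\lesssim\omega^{2/n}(G^2+|u|^2).$$
Since $4/n<\alpha<4/\gamma$, a geometric mean of these bounds controls $|u|^{\alpha+2}$ with a positive power of $\omega$. We can therefore fix $\omega=\omega(A,\vare)$ so small that
\begin{align}\label{exceptional}
\int_{Z(t)}|u|^{\alpha+2}\leq\vare(M_0+K).
\end{align}

\subsubsection*{Step 3: Choice of $R$ and the trace of $S$}
Let $\sigma_*=-\log R$. At a point with $\rho_0\geq\omega$, \eqref{coarse} gives $e^{g_{\sigma_*}}\gtrsim\omega R/\eta$. Choose $R$ so large that this forces $e^{\vare g_{\sigma_*}}\geq C_1/\vare$. This also fixes $R'$. The choices of $\eta$, $\omega$ and $R$ did not depend on $R'$ or $\rho_*$.

At such a point $J_{\sigma_*}\geq1/\vare\geq2$ by \eqref{clock1}. Lemma \ref{lem flow} yields $\tr S_{\sigma_*}\geq d-n\beta$. Moreover $\int_{\sigma_*}^\infty w\,d\sigma\leq J_{\sigma_*}^{-1}\leq\vare$, so that
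$$\tr S\geq d-n\beta-C\vare\qquad\text{where }\rho_0\geq\omega.$$

At a point outside $Z_{\sigma_+}(t)$ with $\rho_0<\omega$, we have $\rho_\sigma>Ar^{-\gamma}$ for some $\sigma\in[0,\sigma_+]$. By \eqref{off}, this can happen only if $P(t)>\Lambda$. By \eqref{clock1} and the choice of $A$, it implies $J_{\sigma_+}\geq2$. Lemma \ref{lem flow} then gives $\tr S\geq k-n\beta$.

Finally, $\tr S\geq-n\beta$ everywhere. Put $l=d$ if $P(t)\leq\Lambda$ and $l=k$ otherwise. We have shown that
\begin{align}\label{trace}
\tr S\geq l-n\beta-C\vare-d\,\mathbf 1_{Z_{\sigma_+}(t)}.
\end{align}

\subsubsection*{Step 4: Conclusion}
Inserting \eqref{kinetic} and \eqref{trace} into \eqref{Vprime}, and using $p_1<\frac12$, we obtain
$$\mathcal V'\leq-\mathcal D+\Big(\frac{n\beta}2+C\vare^{1/2}\Big)(K+P)+p_d\int_{Z_{\sigma_+}(t)}|u|^{\alpha+2}.$$
By \eqref{bounded}, $|\mathcal V|\lesssim R'M_0^{1/2}K^{1/2}$ uniformly in $\sigma_+$. We integrate over $[t_1,t_2]$, let $\sigma_+\to\infty$ by dominated convergence, and apply \eqref{exceptional}. For $\vare$ small in terms of the fixed constants, the result is \eqref{main}.
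\end{proof}

\section{Finite time blow-up below ground states}\label{sec blowup}

\subsection{Proof of Theorem \ref{thm apriori}}
\begin{proof}[Proof of Theorem \ref{thm apriori}]
Constants may now depend on $M_0$ and $E_0$. Put
$$\mu=\frac{k\alpha-4}{2(\alpha+2)},\qquad\Lambda=1+\frac{4E_0}\mu.$$
By \eqref{range} we have $\mu>0$. Conservation of energy gives $K\leq2E_0+P$, so that $M_0+K+P\lesssim1+P$. It also gives
\begin{align}\label{large}
\mathcal D=\mu P-2E(u)\geq\frac\mu2P\qquad\text{when }P>\Lambda.
\end{align}

(i) When $P\leq\Lambda$ we have $\mathcal D\geq-K\geq-2E_0-\Lambda$. Hence $\mathcal D\geq\frac\mu2P-C$ at all times. Proposition \ref{prop main} with a small $\beta$ yields, for all $t'<t''$ in $I_{\max}$,
$$\int_{t'}^{t''}K\,dt\leq C_2(t''-t')+C_2\big(K(t')^{1/2}+K(t'')^{1/2}\big).$$
For $s\in[0,h]$ let $Y(s)=\int_{t_1-s}^{t_2+s}K\,dt$. Then
$$Y\leq C_2(t_2-t_1+2h)+C_2(2Y')^{1/2}.$$
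Either $Y(0)\leq2C_2(t_2-t_1+2h)$, or $Y^2\leq8C_2^2Y'$ on $[0,h]$. In the second case, integrating $(-1/Y)'$ gives $Y(0)\leq8C_2^2/h$. This proves (i).

(ii) By \eqref{large} and the assumption, $\mathcal D\geq c(1+P)$ on $I$ with $c=\min\{\frac\nu{1+\Lambda},\frac\mu4\}$. We apply Proposition \ref{prop main} with $\beta$ small in terms of $c$ and absorb the first term on its right side. This gives, for all $t'<t''$ in $I$,
$$\int_{t'}^{t''}(1+K)\,dt\leq C_3\big(K(t')^{1/2}+K(t'')^{1/2}\big).$$
Suppose that $[t_0-2s_0,t_0+2s_0]\subset I$, and let $Y(s)=\int_{t_0-s}^{t_0+s}(1+K)\,dt$. Then $Y(s)\geq2s$ and $Y^2\leq2C_3^2Y'$. Integration over $[s_0,2s_0]$ gives
$$\frac{s_0}{2C_3^2}\leq\frac1{Y(s_0)}\leq\frac1{2s_0}.$$
Hence $s_0\leq C_3$, and $|I|\leq4C_3$.

(iii) Since $|Q|\leq p_dP$ when $Q\leq0$, \eqref{large} implies $\mathcal D\gtrsim|Q(u(t))|$ for all $t\geq0$. By (i), for each $T\geq1$ there is $T'\in[T,T+1]$ with $K(T')\lesssim1$. By (i) and conservation of energy, we also have $\int_0^{T'}(M_0+K+P)\,dt\leq C_uT$, with $C_u$ depending on $u$. Proposition \ref{prop main} on $[0,T']$ now gives
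$$\limsup_{T\to\infty}\frac1T\int_0^T|Q(u(t))|\,dt\lesssim\beta C_u.$$
Since $\beta$ is arbitrary, (iii) follows.
\end{proof}

\subsection{Proofs of Theorems \ref{thm wave} and \ref{thm eucl}}
It remains to recall the variational argument that keeps the semivirial away from zero, compare \cite{Luo1}.

\begin{lemma}[Energy trapping]\label{lem trap}
Let $u$ be a solution on $\R^d\times\T$ with $M(u)=c$, $E(u)<m_c$ and $Q(u(0))<0$. Then
$$Q(u(t))\leq-2(m_c-E(u))\qquad\text{for all }t\in I_{\max}.$$
The same holds on $\R^d$ with $\widehat m_c$ in place of $m_c$.
\end{lemma}

\begin{proof}
By the definition of $m_c$, the continuous function $Q(u(t))$ cannot vanish, so it stays negative. Let $\phi=u(t)$ and $\phi^s(x,y)=s^{d/2}\phi(sx,y)$. Then $M(\phi^s)=c$. Since $\alpha d>4$, there is $s\in(0,1)$ with $Q(\phi^s)=0$. The quantity
$$E(\phi^s)-\frac12Q(\phi^s)=\frac12\|\pt_y\phi\|_2^2+\frac{\alpha d-4}{4(\alpha+2)}s^{\alpha d/2}\|\phi\|_{\alpha+2}^{\alpha+2}$$
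is increasing in $s$. Hence $E(\phi)-\frac12Q(\phi)\geq E(\phi^s)\geq m_c$. On $\R^d$ the variable $y$ is simply absent.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm wave}]
By Lemma \ref{lem trap}, $Q(u(t))\leq-2\nu$ on $I_{\max}$. Apply Theorem \ref{thm apriori} (ii) with $M_0=c$ and $E_0=m_c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm eucl}]
The scaling $u\mapsto s^{2/\alpha}u(s^2t,sx)$ multiplies the mass by $s^{-2s_c}$ and the lifespan by $s^{-2}$. It preserves the sign of $Q$ and the ratio $E(u)/\widehat m_{M(u)}$. We may therefore assume $M(u)=1$. Lemma \ref{lem trap} then gives $Q(u(t))\leq-2\nu\widehat m_1<0$ on $I_{\max}$, and Theorem \ref{thm apriori} (ii) completes the proof.
\end{proof}

\end{document}
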